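\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cy}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{rk}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\tm}{\mathrm{time}}
\newcommand{\Pos}{\mathsf{Pos}}
\newcommand{\Run}{\mathsf{Run}}
\newcommand{\Init}{\mathsf{Init}}
\newcommand{\Fin}{\mathsf{Fin}}
\newcommand{\Acc}{\mathsf{Acc}}
\newcommand{\El}{\mathsf{El}}

\begin{document}
\title{Almost quadratic Dehn functions and\\ Higman embeddings with quadratic overhead}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $T$ be the time function, recursive or not, of a nondeterministic Turing machine. We embed any finitely generated group whose word problem is accepted in time $T$ into a finitely presented group whose Dehn function is equivalent to the superadditive closure of $T^2$. Hence groups with almost quadratic Dehn function have word problems of all recursively enumerable degrees, and every group with linear time word problem embeds in a group with quadratic Dehn function. The construction also gives a Dehn function which is not equivalent to a superadditive function.
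\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Formulation of results}

The {\em Dehn function} $\delta_H(n)$ of a finitely presented group $H$ is the largest area of a word of length at most $n$ that is trivial in $H$. We write $f\preceq g$ if $f(n)\le cg(cn)+cn$ for some $c$ and all $n$, and $f\sim g$ if $f\preceq g\preceq f$. A function is {\em almost quadratic} if it is $O(n^2)$ along an infinite set of integers.

Our Turing machines are multi-tape and nondeterministic. For an accepted word $w$, let $\tm(w)$ be the length of a shortest accepting computation. The {\em time function} $T(n)$ is the maximum of $n$ and the numbers $\tm(w)$ for accepted words $w$ of length at most $n$. It need not be recursive.

Ol'shanskii \cite{O12} proved that a group with almost quadratic Dehn function can have undecidable word problem. We show that one can also prescribe the degree of undecidability, the size of the intervals on which the quadratic bound holds, and a subgroup.

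\begin{theorem}\label{th1}
Let $\mathbf d$ be a recursively enumerable Turing degree, $\Phi$ a recursive function, and $G$ a finitely generated group whose word problem is accepted in linear time. Then $G$ is an undistorted subgroup of a finitely presented group $H$ such that
\begin{enumerate}
\item the word problem of $H$ has degree $\mathbf d$;
\item for some $C$ and infinitely many $b$, we have $\delta_H(n)\le Cn^2$ whenever $b\le n\le\Phi(b)$.
\end{enumerate}
\end{theorem}

The bound cannot be lowered to $o(n^2)$ unless $H$ is hyperbolic (see \cite[Section 1.1]{O12}). Nor can one group with undecidable word problem serve for all $\Phi$. Indeed, given $b$, a search then finds a number $n\ge b$ with $\delta_H(n)>bn^2$, and we may call this number $\Phi(b)$.

Theorem \ref{th1} comes from a statement about arbitrary machines. The {\em superadditive closure} of $f$ is $\overline f(n)=\max\sum f(n_i)$, the maximum being taken over the partitions $n=\sum n_i$ into positive integers.

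\begin{theorem}\label{th2}
Let $T$ be the time function of a Turing machine $M$, and let $G$ be a finitely generated group whose word problem is accepted by a machine with time function $\preceq T$. Then $G$ is an undistorted subgroup of a finitely presented group $H$ with
$$\delta_H\sim\overline{T^2}.$$
The word problem of $H$ is Turing equivalent to the language of $M$.
\end{theorem}

\begin{rk}
When $T^4$ is superadditive, Sapir, Birget and Rips \cite{SBR} realized it as a Dehn function, and Birget, Ol'shanskii, Rips and Sapir \cite{BORS} obtained embeddings with the bound $n^2T(n^2)^4$. Wagner \cite{W} improved the latter to $n^4+(\overline T)^{2+\varepsilon}$ and announced a further, nearly optimal, improvement. Chornomaz and Wagner \cite[Section 2]{CW} conjectured the bound $T^{2+\varepsilon}$ for superadditive $T^2$. Theorem \ref{th2} proves their conjecture with $\varepsilon=0$.

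If $T$ is the time function of an $S$-machine, Gillis and Wagner \cite{GW} construct a group with $T^2\preceq\delta\preceq(\overline T)^2$. Their theorem gives no embedding, and the passage from Turing machines to $S$-machines in \cite{CW} replaces $T$ by $T^{1+\varepsilon}$. The position of the bar also matters, since $(\overline T)^2$ is almost quadratic only for linear $T$.
\end{rk}

\begin{cy}
Every finitely generated group whose word problem is accepted in nondeterministic linear time is an undistorted subgroup of a finitely presented group with quadratic Dehn function.
\end{cy}

This is the case $T(n)=n$, and the group $\Z^2$ shows that it is optimal. It applies, for example, to the first Grigorchuk group (see \cite{B} for its word problem). For free Burnside groups of large exponent the conclusion is due to Wagner (see \cite{W}).

The set of exponents of Dehn functions was described in \cite{SBR,O18} modulo a conjecture in complexity theory; see \cite{S}. Theorem \ref{th2} gives an unconditional description.

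\begin{cy}\label{spec}
Let $\alpha\ge2$. The function $n^\alpha$ is equivalent to a Dehn function if and only if there is a set $S$ of pairs of integers, lying in the class $\Sigma_2^p$ in unary notation, such that $\max\{j:(n,j)\in S\}=\alpha\log_2n+O(1)$ for large $n$.
\end{cy}

One may ask whether the closure in Theorem \ref{th2} is forced. It would be under the conjecture of Guba and Sapir \cite[Conjecture 1]{GS} that every Dehn function is equivalent to a superadditive function. We disprove that conjecture.

\begin{theorem}\label{th3}
There is a finitely presented group whose Dehn function is not equivalent to any superadditive function.
\end{theorem}

We do not know whether $T^2$ itself is always equivalent to a Dehn function.

\subsection{A short description of the proof of Theorem \ref{th2}}

We first allow infinitely many generators and relators. They are indexed by tuples $x$ of elements of a free group, and a relator costs about $\|x\|^2$. Such a presentation can express a one-way implication: if certain generators are trivial, then so is another one. The machine therefore need not be made symmetric. A computation of length $t$ is certified by cutting it into $100$ parts and recursing, at total cost $O(t^2)$ (Section \ref{mach}).

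It remains to pass to a finite presentation without loss. In Section \ref{gam} we cut every relator into boundedly many loops of one standard shape $W(x)$. In Section \ref{hub} we build a finite complex in which these loops have quadratic area. In both complexes, a path with ends on the common boundary can be shortened until it lies in that boundary. The area spent on each shortening is controlled by the length gained, so the estimates survive the gluing (Section \ref{upper}).

Several ingredients are borrowed. Paying for area by a drop of the perimeter, and weighting the generators unequally, come from \cite{O12}. The complex of Section \ref{hub} is a small $S$-machine with a hub \cite{SBR}, whose tapes are products of free groups; its two phases are related to the running state letters of \cite{O18,OS}. Generators are encoded by small cancellation words as in \cite{O97}. Lemma \ref{tree} is a form of Greendlinger's lemma, of the kind known for graphical presentations \cite{Ol} and rotating families \cite{DGO}. The rules of Section \ref{mach} follow Smullyan's formal systems \cite{Sm} and Savitch's subdivision of computations. The Appendix replaces Sapir's sparse set from \cite{O12} by a padded deficiency set of Dekker \cite{D}.

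\section{Two auxiliary lemmas}

Throughout, $F$ is the free group on a finite alphabet. We denote by $\|\cdot\|$ the word length of a group element, or the number of letters in a word. Groups obtained from $F$ by direct and free products have at most quadratic Dehn functions, and we use this without comment.

\subsection{Small cancellation over a tree}

Let a group $B$ act on a tree without inversions, and let $\tau(g)$ be the translation length of $g$. A {\em $\kappa$-family} is a $B$-invariant set of subtrees $\Lambda$, with subgroups $R_\Lambda$ stabilizing them, such that
\begin{itemize}
\item $R_{g\Lambda}=gR_\Lambda g^{-1}$;
\item different subtrees have no common segment of more than $\kappa$ edges;
\item $\tau(n)>6\kappa$ for every nontrivial $n\in R_\Lambda$.
\end{itemize}
The axis of such an element $n$ lies in $\Lambda$ and determines $\Lambda$.

A {\em factorization} of $g$ is an expression $g=n_1\cdots n_r$ with terms in the groups $R_\Lambda$. The least possible $r$ is the {\em rank} of $g$. A {\em Hurwitz move} replaces adjacent terms $n,n'$ by $nn'n^{-1},n$, or conversely. A factorization is {\em irreducible} if its terms are nontrivial and Hurwitz moves never produce two terms in the same $R_\Lambda$. Any factorization can be made irreducible by Hurwitz moves, by multiplying adjacent terms from the same $R_\Lambda$, and by deleting trivial terms. In particular, shortest factorizations are irreducible.

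\begin{lemma}\label{tree}
Let $g=n_1\cdots n_r$ be irreducible, $r\ge1$, and let $o$ be a vertex.

(a) After Hurwitz moves, the axis of $n_1$ has a segment of $\tau(n_1)-5\kappa$ edges in common with $[o,go]$.

(b) If $g$ stabilizes a subtree $\Lambda$ of the family, then $r=1$ and $g\in R_\Lambda$.

(c) If $n_1,n\in R_\Lambda$, then $gn^{-1}$ has rank at most $r$, and less than $r$ if $n=n_1$.
\end{lemma}

\begin{proof}
(a) We induct on $r$. Take a disc $\Sigma$ with $r$ holes and a base point on its outer boundary, and send the standard generators of $\pi_1\Sigma$ to $n_1,\dots,n_r$. Changing the system of disjoint paths from the base point to the holes amounts to Hurwitz moves. Map the universal cover of $\Sigma$ equivariantly to the tree, so that the boundaries of the holes run monotonically along the corresponding axes and the outer boundary runs along $[o,go]$. Make the map transverse to the midpoints of the edges. Their preimages give disjoint circles and arcs in $\Sigma$. We ignore the circles. The $i$-th hole carries $\tau(n_i)$ ends of arcs.

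Suppose that an arc joins a hole to itself. By monotonicity, the disc that it cuts off contains other holes. This disc is of the same kind as $\Sigma$, and its outer boundary follows the axis of the first hole. By induction, that axis shares more than $\kappa$ edges with the axis of one of the inner holes. Then two terms lie in the same $R_\Lambda$, a contradiction.

Call two arcs {\em parallel} if they cut out a rectangle that contains neither a hole nor the base point. A {\em bundle} is a class of parallel arcs. A bundle joining two holes has at most $\kappa$ arcs, again by irreducibility.

Consider $\Sigma$ and the discs cut off from the base point either by one arc with both ends on the outer boundary, or by two arcs from the outer boundary to a hole $v_0$. Choose a minimal one among those that contain holes, and let it contain $V$ holes. Each of these has at most one bundle going to the outer boundary. These holes, $v_0$ if present, and the bundles between them form a plane graph without loops, in which only the outer face can be a bigon. By Euler's formula it has fewer than $3V$ edges. Hence one of the $V$ holes meets at most five of these bundles. Its remaining arcs form a single bundle going to the outer boundary, which proves (a).

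(b) Choose $o$ in $\Lambda$. By (a) we may assume that $n_1\in R_\Lambda$. If $r>1$, the same argument for $n_2\cdots n_r$ gives a second term in $R_\Lambda$.

(c) We have $gn^{-1}=(n_1n^{-1})\cdot n(n_2\cdots n_r)n^{-1}$.
\end{proof}

\subsection{Diagonal subgroups}

Let $I$ be a finite set. For a letter $y$ and $J\subseteq I$, let $y_J\in F^I$ have coordinates $y$ on $J$ and $1$ elsewhere. Suppose that $F^I$ is generated by the letters $y_J$, where $J$ runs over a given family of nonempty sets. Pairwise disjoint members $J_1,\dots,J_s$ of the family define a subgroup $E\cong F^s$ generated by the letters $y_{J_i}$.

\begin{lemma}\label{diag}
Let a word $p$ represent an element of length $k$ in $E$. Suppose that $p$ has at most $k+e$ letters, of which at most $e$ are not letters of $E$. Then $p$ can be transformed into a geodesic word of $E$ with area $O(e\|p\|)$.
\end{lemma}

\begin{proof}
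We may assume that $1\le e\le\|p\|$. Let $p$ represent $(x_1,\dots,x_s)\in E$. It has at least $\|x_i\|-e$ letters of each type $J_i$, and hence $\|x_i\|+O(e)$ of them. So its projection to any coordinate in $J_i$ is a path in a tree which is longer than the geodesic $x_i$ by only $O(e)$.

It follows that a prefix of $p$ with $t_i$ letters of type $J_i$ ends within $O(e)$ of the point of $E$ whose $i$-th coordinate is the prefix of $x_i$ of length $\min(t_i,\|x_i\|)$. These points lie in order on a geodesic of $E$. The loop formed by $p$ and this geodesic thus splits into $O(\|p\|/e)$ loops of length $O(e)$.
\end{proof}

\section{Machines and parametric presentations}\label{mach}

\subsection{Parametric presentations}

A {\em parametric presentation} of a group $A$ consists of the following data.
\begin{itemize}
\item Finitely many {\em symbols} $\mathsf s$, each with an arity $k\ge1$. For $y\in F^k$ there is a generator $\mathsf s(y)$ of {\em weight} $1+\|y\|$.
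\item Finitely many {\em schemes}. A scheme $r(x)$ is a nonempty group word in expressions $\mathsf s(y)$, where the coordinates of $y$ are group words in variables $x_1,\dots,x_k$, $k\ge1$. For each $x\in F^k$, the {\em instance} $r(x)$ is a relator of {\em cost} $(1+\|x\|)^2$.
\item A set of {\em single relators}, each with a positive integer cost.
\end{itemize}
We measure the length $|w|$ of a word by the weights and its area by the costs. This defines a length function on $A$ and a Dehn function $\delta_A$. Sections \ref{hub}--\ref{upper} prove the following.

\begin{prop}\label{emb}
Every parametric presentation of a group $A$ gives a finitely generated group $H(A)\supseteq A$ with these properties.

(a) $H(A)$ is obtained by imposing the single relators, with their costs, on a finitely presented group that depends only on the symbols and schemes. The inclusion of $A$ is bi-Lipschitz.

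(b) If $f$ is superadditive, $f(n)\ge n^2$ and $\delta_A\preceq f$, then $\delta_{H(A)}\preceq f$.

(c) Let $w,c_1,\dots,c_k\in A$, and let $w$ be a product of $H(A)$-conjugates of $c_1,\dots,c_k$. Then the list $c_1,\dots,c_k$ can be partitioned into classes so that $w$ is a product of $A$-conjugates of the members of the first (possibly empty) class, and $1$ is such a product for each other class.
\end{prop}

\subsection{The machine}

Let $G=\langle X\rangle$, $M$ and $T$ be as in Theorem \ref{th2}, and put $f=\overline{T^2}$. Let $M_1$ be the machine for the word problem of $G$, and let $M_2=M$. The alphabet of $F$ contains $X$, three further letters $a,b,c$, and the auxiliary letters needed below.

A {\em configuration} is an element of $F^d$ whose first $d-3$ coordinates, the {\em stacks}, are positive words. The other three coordinates are the {\em registers}. A {\em command} is a pair $(\alpha,\beta)$ of configurations, where $\alpha$ has trivial registers. It transforms $y\alpha$ into $y\beta$ for every configuration $y$.

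Using two stacks for each tape, one for the state, and bottom markers, we get a finite set of commands that work as follows. Starting from a fixed configuration $s_0$ with trivial registers, they choose $i\in\{1,2\}$ and write an arbitrary input $w$ of $M_i$, multiplying the first register by its letters. Then they simulate $M_i$. If it accepts, they clear the tapes and stop with fixed stack contents $s_i$, which occur in no other situation. Every command multiplies the second register by $a$ and the third by $b$.

So if $(s_i,u,v,v')$ is reachable from $s_0$, then $u$ is the value in $F$ of a word $w$ accepted by $M_i$, and $(v,v')=(a^t,b^t)$ with $t\ge\tm(w)$. Every accepted $w$ occurs with $t=O(\tm(w)+\|w\|+1)$.

We use the following generators, called {\em statements}.
\begin{itemize}
\item $\Pos(x)$ is {\em true} if $x$ is a positive word.
\item $\Run(z,z')$ is true if $z$ is a configuration and $z'$ is reachable from it.
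\item $\Init(z)$ is true if $z=s_0$, and $\Fin_i(z)$ is true if $z=s_i$.
\item $\Acc(u)$ is true if $M$ accepts $u$.
\end{itemize}
There are also generators $\El(u)$, $u\in F$. The {\em axioms} are $\Pos(1)$, $\Pos(y)$ for the letters $y$, $\Run(1,1)$, $\Run(\alpha,\beta)$ for the commands, $\Init(s_0)$ and $\Fin_i(s_i)$. There are four {\em rules}:
\begin{align}
\Pos(x_1\cdots x_{100})&\Leftarrow\Pos(x_1),\dots,\Pos(x_{100});\tag{R1}\\
\Run(z_0,z_{100})&\Leftarrow\Run(\alpha_i,\beta_i),\ \Pos(y_{ij})\quad(i\le100,\ j\le d-3);\tag{R2}\\
\El(u)&\Leftarrow\Init(z),\ \Fin_1(z'),\ \Run(z,(z',u,v,v'));\tag{R3}\\
\Acc(u)&\Leftarrow\Init(z),\ \Fin_2(z'),\ \Run(z,(z',u,v,v')),\ \El([v,v']).\tag{R4}
\end{align}
The variables of (R2) are the coordinates of $z_0,\alpha_i,\beta_i$. We put $y_i=z_{i-1}\alpha_i^{-1}$ and $z_i=y_i\beta_i$, and $y_{ij}$ is the $j$-th coordinate of $y_i$.

\subsection{The group $A$}

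To a rule $p_0\Leftarrow p_1,\dots,p_e$ we assign the scheme
\begin{equation}\label{rule}
p_0=\prod_{j=1}^e\prod_{l=1}^{30}\mathsf t_{jl}^{-1}\,p_j^{(-1)^l}\,\mathsf t_{jl}.
\end{equation}
Here the $\mathsf t_{jl}$ are new symbols belonging to this rule. Their common argument lists the variables of the rule and all arguments of $p_0,\dots,p_e$. Thus different instances have no $\mathsf t$-letters in common, and a $\mathsf t$-letter is at least as heavy as any other generator in its instance.

The group $A$ is given by these four schemes, the scheme $\El(uv)=\El(u)\El(v)$, and finitely many single relators of cost $1$, namely the axioms and $\rho=[\El(a),\El(b)]$.

\begin{lemma}\label{true}
A true statement $p$ whose symbol is not $\Acc$ is trivial in $A$ and has area $O(|p|^2)$.
\end{lemma}

\begin{proof}
Cutting a positive word into $100$ nearly equal parts and applying (R1), we get the recursion
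$$a(t)\le Ct^2+30\cdot100\,a(\lceil t/100\rceil)$$
for the largest area of $\Pos(x)$ with $\|x\|\le t$. Since $3000<100^2$, we have $a(t)=O(t^2)$.

Removing the untouched parts of the stacks and the initial contents of the registers from a computation of length $t$ leaves a computation whose configurations have length $O(t)$. For such trimmed computations (R2) gives the same recursion. One more application of (R2) reduces any true statement $\Run(z,z')$ to a trimmed one. Finally, the second register shows that $t\le\|z\|+\|z'\|$.
\end{proof}

\begin{lemma}\label{Aup}
We have $\delta_A\preceq f$, and $x\mapsto\El(x)$, $x\in X$, defines a bi-Lipschitz embedding $G\to A$.
\end{lemma}

\begin{proof}
Let $V$ be the free product of $G$, of $\Z^2=\langle a,b\rangle$, and of the free group on the remaining letters and the false statements. A word without $\mathsf t$-letters has a value in $V$, where $\El(u)$ means $u$ and true statements mean $1$.

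Suppose that such a word, of weight $n$, is trivial in $V$. We claim that its area in $A$ is $O(f(Cn))$. By repeated halving, the passage between $\El(u)$ and a product of $k$ generators $\El(y)^{\pm1}$ spelling $u$ costs $O(1+k^2)$. So, by (R3) and Lemma \ref{true}, a trivial word of length $k$ in $G$ costs $O(T(Ck)^2)$. A trivial word in $\Z^2$ costs $O(k^2)$. By (R4), a true statement $\Acc(u)$ of weight $k$ costs $O(T(k)^2)$. Deleting true statements and trivial syllables one at a time proves the claim, since $f$ is superadditive.

If all premises in an instance of (\ref{rule}) are trivial in $V$, then so is the conclusion. Hence $A$ is the quotient of $V*F(\mathsf t)$ by the other instances, from which we delete the blocks of trivial premises. Consider the Bass--Serre tree whose edges correspond to the $\mathsf t$-letters. Each remaining instance has translation length at least $60$. Among three consecutive edges of its axis there are two with different letters, and they determine the instance and the position in it. So the translates of these axes, with the cyclic groups generated by the conjugates of the relators, form a $2$-family. By Lemma \ref{tree}(a), $V$ embeds in $A$.

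Let a word $w$ with $\mathsf t$-letters represent an element of $V$. If it has a subword $\mathsf t^{\mp1}v\mathsf t^{\pm1}$ with $v$ trivial in $V$, we delete that subword. Otherwise Lemma \ref{tree}(a) gives a subword containing all but $10$ of the $\mathsf t$-letters of an instance, and so at least $50$ of them. We replace it by the complementary part of the instance, which has at most $21$ generators.

In both cases a subword of weight $k$ loses at least half of its weight, at cost $O(f(Ck))$. So, at total cost $O(f(C'|w|))$, we reach a word of weight at most $|w|$ without $\mathsf t$-letters. The claim above and the retraction $V\to G$ finish the proof.
\end{proof}

Let $A'$ be defined as $A$ but without the relator $\rho$.

\begin{lemma}\label{Alow}
Let $M$ accept $u_1,\dots,u_e$. In $A'$, the element
$$w=\Acc(u_1)\El(c)\cdots\Acc(u_e)\El(c)\cdot\El(c)^{-e}$$
is not a product of fewer than $\sum\tm(u_i)^2$ conjugates of $\rho^{\pm1}$. The element $\El([a^n,b^n])$ is not a product of fewer than $n^2$ such conjugates.
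\end{lemma}

\begin{proof}
We define an action of $A'$ on $\Z^2\times\Z/2$. Let $a$ add $1$ to the first coordinate. Let $b$ add $1$ to the second coordinate, changing the sheet at the points $(i,0)$ with $i>0$. Then $[a^t,b^t]$ is a product of $t^2$ disjoint transpositions. Let $c$ be a long translation, and let the other letters act trivially. This defines the action of all $\El(u)$.

A false statement acts as a fixed involution $\iota$ with infinitely many transpositions and infinitely many fixed points. A true statement $\Acc(u)$ acts as a product of $2\,\tm(u)^2$ disjoint transpositions. Other true statements act trivially.

We choose the $\mathsf t$-letters separately in each instance of (\ref{rule}). Two consecutive factors with the same premise cancel if their $\mathsf t$-letters act trivially. Every permutation is a product of two elements of order at most $2$, and each such element is a product of two conjugates of $\iota$. So an instance with a false statement among its premises can be satisfied. In the other instances of (R1)--(R3) the conclusion acts trivially. In the other instances of (R4), the last premise is a product of $t^2\ge\tm(u)^2$ disjoint transpositions, and two of its conjugates give $\Acc(u)$.

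Now $\rho$ acts as one transposition. If the translation $c$ is long enough, $w$ acts as $2\sum\tm(u_i)^2$ disjoint transpositions. Both assertions follow.
\end{proof}

\section{A complex with a hub}\label{hub}

\subsection{Weighted paths}

Fix a parametric presentation and a function $f$ as in Proposition \ref{emb}(b). Such a function always exists.

A finite graph of finitely presented groups, in which the generators of the edge groups are sent to generators, defines a finite $2$-complex. Its edges are the {\em letters} of the vertex groups and the {\em $q$-edges} of the graph. We lift paths to the universal cover and project them to the Bass--Serre tree without changing notation. The terminal point of $p$ is $p_+$. A path is {\em reduced} if it does not backtrack in the tree.

Every edge will have a positive integer weight, and $|p|$ is the total weight of $p$. The replacement of $p$ by a homotopic path $p'$ is {\em cheap} if the {\em gain} $\gamma=|p|-|p'|$ is positive and
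\begin{equation}\label{cheap}
\mathrm{Area}(p^{-1}p')\le C\bigl(|p|\gamma+f(C\gamma)\bigr).
\end{equation}
A path is {\em taut} if none of its subpaths has a cheap replacement. Areas refer to the complex assembled in Section \ref{upper}. The constant $C$ is chosen last and exceeds the implied constants in the estimates below.

\subsection{The complexes $L$ and $K$}

Put $P=F^k$, $U=P\times P$ and $\sigma(x)=(x^{-1},x)$. Let $L^\circ$ be a cycle of $m\ge1000$ edges $e_1,\dots,e_m$ with trivial edge groups and with a copy of $U$, called a {\em tape}, at each vertex. Its letters have given weights $2$ or $3$, and the edges $e_i$ have weights $2$ or $4$. The complex $L$ is obtained by attaching cells along all the loops
$$W(x)=\sigma(x)e_1\,\sigma(x)e_2\cdots\sigma(x)e_m,\qquad x\in P.$$

Let $\Theta=\theta(P)*\xi(P)$ be the free product of two copies of $P$, and let $\phi:\Theta\to P$ be the identity on both. The complex $K^\circ$ is a cycle of $2m$ vertex groups, alternately {\em inner} and {\em outer}. Each comes with two embeddings $l,r$ of $\Theta$.
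\begin{itemize}
\item An inner group is $U\times\Theta$, with $l(h)=((\phi(h),1),h)$ and $r(h)=((1,\phi(h)),h)$.
\item An outer group is $(U\times\xi(P))*\theta(P)$. On $\xi(P)$ the maps $l,r$ are given by the same formulas, and on $\theta(P)$ both are the identity.
\end{itemize}
The edge relations are $r(h)q_i=q_il(h)$. The generators are the letters of the tapes $U$ and the {\em height letters}, which are the images of the letters of $\Theta$ under $l$ and $r$. The complex $K$ is $K^\circ$ with one more cell, attached along the {\em hub} $q_1\cdots q_{2m}$.

We embed $L^\circ$ in $K^\circ$ using the outer tapes, so that each $e_i$ becomes two $q$-edges of half its weight. Reduced paths remain reduced. Paths coming from $L^\circ$ are called {\em $L$-paths}. The $q$-edges and the outer tape letters are {\em light}. All other letters are {\em heavy} and have weight $\lambda=100m$.

Killing the tapes and the $q$-edges assigns to each path a {\em height} in $\Theta$. Vertices of the universal cover then have heights relative to any chosen vertex. A lift of a vertex complex is a {\em sector}. Each adjacent edge of the tree is attached to it along a coset of $l(\Theta)$ or $r(\Theta)$, called a {\em side}. Put $\Pi=\theta(P)\xi(P)$. We need two observations.
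\begin{itemize}
\item[(K1)] In an inner group, a path from $l(h)$ to $r(h')$ has at least $\|\phi(h)\|+\|\phi(h')\|$ letters.
\item[(K2)] In an outer group, $l(\Theta)\cap r(\Theta)=\theta(P)$, and every path from $l(\Theta)$ to $r(\Theta)$ has a vertex with height in $\Pi$.
\end{itemize}
For (K1), project to $U$. For (K2), note that $l(\xi(v))\ne r(\xi(v))$ if $v\ne1$. So the normal forms of $l(h)$ and $r(h')$ part no later than in their first $\xi$-syllables.

The {\em circle at height $h$} is the loop that reads $l(h)^{-1}r(h)$ in every vertex group. It is the conjugate of the hub by $l(h)$. If it is written as a path $\omega$, its area is $O((|\omega|+\|h\|)^2)$. For $h=\theta(x)^{-1}\xi(x)$ this circle is $W(x)$. Hence
\begin{equation}\label{W}
\mathrm{Area}\,W(x)=O((1+\|x\|)^2).
\end{equation}

The axes of the conjugates of the hub are the {\em hub lines}. They form a $2$-family. Indeed, suppose that two lifts of a power of the hub cross the same three consecutive edges of the tree, at relative height $h$. Then $l(h)=r(h)$ in groups of both kinds. So $h\in\theta(P)$ and $\phi(h)=1$, whence $h=1$ and the lifts coincide.

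\subsection{Taut paths in $K$}

\begin{lemma}\label{return}
Let $p$ begin and end on a side $E$ of an outer sector $S$, and suppose that it does not cross the edge of the tree attached along $E$. Then $p$ can be transformed into a geodesic word $p'$ of $E$ with area $O(|p|(|p|-|p'|))$.
\end{lemma}

\begin{proof}
Let $h$ be the height of $p$, so that $|p'|=\lambda\|h\|$, and put $e=|p|-|p'|$. The path $p$ has at most $\|h\|+e$ edges.

If $p$ visits another outer sector, it has a subpath $qp_1q^{-1}$, where $p_1$ satisfies the hypothesis for that sector. By induction on the number of $q$-edges we straighten $p_1$, and then push the result across $q$. Areas and gains add up. So we may assume that $p$ stays in $S$ except for visits $qp_iq^{-1}$ to adjacent inner sectors. Replace each visit by a geodesic word $w_i$ in the corresponding side $E_i\ne E$ of $S$. Call the resulting word $\tilde p$.

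The normal form of the value of $\tilde p$ runs through cosets $Z_1,\dots,Z_s$ of the two free factors, one for each syllable $h_j$ of $h$. Consecutive cosets meet in cut points, which lie in $E$. After deleting closed subpaths with at most $e$ letters in total, $\tilde p$ becomes a product of words in $Z_1,\dots,Z_s$ of lengths $\|h_j\|+e_j$, where $\sum e_j\le e$.

Call a letter of these words {\em good} if it is a generator of $E$. In a $\theta$-syllable all letters are good. In a $\xi$-syllable there are at most $e_j$ tape letters, so projection to one factor of $U$ shows that at least $\|h_j\|-e_j$ letters are good. Thus all but $3e$ letters of $\tilde p$ are good. By Lemma \ref{diag}, the passage from $\tilde p$ to $p'$ has area $O(e|p|)$, for any choice of the words $w_i$.

We claim that the good letters of $w_i$ lie in one syllable of $w_i$. Otherwise $w_i$ passes through the cut points between two different cosets $Z_j$. So $E_i$ meets $E$, and one of them is a coset of $l(\Theta)$ and the other of $r(\Theta)$. Then the $\xi$-letters of $w_i$ are not good. The two cosets therefore belong to $\theta$-syllables and have a $\xi$-syllable between them. Both ends of that syllable lie in $E\cap E_i$, contrary to (K2).

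Hence the numbers $r_i$ of letters of $w_i$ outside its longest syllable satisfy $\sum r_i\le3e$. Let $p_i$ have $\|w_i\|+e_i'$ letters, so that $\sum e_i'\le e$. In $U\times\Theta$ a subword of trivial height equals a tape word. So, with area $O((e_i'+r_i)^2)$, we can rewrite $p_i$ as $w^-p^0w^+$. Here $w^\pm$ are geodesic words of the side, and $p^0$ is a word in $U\times\theta(P)$ or $U\times\xi(P)$ that represents the longest syllable with $O(e_i'+r_i)$ extra letters. Lemma \ref{diag} applies to $p^0$ as above. Therefore suitable words $w_i$ are reached with total area $O(e|p|)$.
\end{proof}

\begin{lemma}\label{around}
If the geodesic of the tree joining the ends of $p$ has $2m-12$ edges on a hub line, then $p$ is not taut.
\end{lemma}

\begin{proof}
By symmetry, let $p$ cross the sectors of this line from their $l$-sides to their $r$-sides. We measure heights from the hub. Choose $2m-13$ or $2m-15$ consecutive sectors, the first and the last being outer. Let $p_1$ be a subpath that goes from the $l$-side of the first to the $r$-side of the last without crossing the two bounding edges of the tree. Cut $p_1$ at its first crossings of the intermediate edges, and group the pieces into at least $m/8$ disjoint {\em blocks} of $14$ sectors each.

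For a block, let $\mu$ be the weight of its light edges. Let $e$ be the number of its heavy letters minus the distance between its end heights. Choose a block for which $\nu=\mu+\lambda e$ is least. We will find a vertex in it through which there is a short circle.

For this purpose, replace each departure from the current sector by the word in the corresponding side with the same height letters. This increases neither $\mu$ nor $e$. By (K2), the first and the seventh outer sectors contain vertices with heights in $\Pi$. The subpath between them has height in $\xi(P)\theta(P)\xi(P)$. So it splits into three parts, each with height in a free factor. It crosses six inner sectors, and two of these crossings lie in a single part.

Let $\psi_1,\psi_2$ and $\psi_3,\psi_4$ be the images under $\phi$ of the heights at the ends of these two crossings. Since $\phi$ is isometric on each free factor, there are at most $\|\psi_1\|+\|\psi_4\|+e$ heavy letters from the beginning of the first crossing to the end of the second. By (K1), the crossings themselves contain at least $\sum\|\psi_i\|$ of them. Hence $\|\psi_2\|\le e$, and there are at most $e$ heavy letters between the crossings.

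Let $o$ be the end of the first crossing and $h$ its height. Then $\|\phi(h)\|\le e$, and the next outer sector is crossed from $l(h)$ with at most $e$ heavy letters and with light weight at most $\mu$. Copying this crossing and returning along the side to height $h$, we write the circle at height $h$ as a path $\omega$ of weight at most $3\nu$ per sector, the $q$-edge included.

By (K2), $h$ is within $e$ of some $\theta(u)\xi(v)$. Projecting the outer crossing to $U$ gives $\|v\|\le\mu+2e$, and we also have $\|uv\|\le2e$. So $\|h\|=O(\nu)$, and $\omega$ has area $O(\nu^2)$.

Write $p_1=p'p''$, cutting at $o$, and insert $\omega^{-1}=\omega_1\omega_0\omega_2$ there. The path $\omega_1$ goes back through the sectors crossed by $p'$, the path $\omega_0$ crosses the at most $15$ missing sectors, and $\omega_2$ goes back through the sectors crossed by $p''$. Apply Lemma \ref{return} to $p'\omega_1$ and to $\omega_2p''$. The two resulting words weigh $\lambda$ times the distances from $h$ to the end heights of $p_1$. By the triangle inequality, we save at least $\nu$ on every block except the chosen one. So the net gain is
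$$\gamma\ge(m/8-1)\nu-48\nu\ge m\nu/16.$$
Thus $|\omega|=O(\gamma)$, and the total area is $O(|p_1|\gamma)$.
\end{proof}

\begin{lemma}\label{K}
If a taut path $p$ is homotopic in $K$ to an $L$-path $\ell$, then $p$ is an $L$-path homotopic to $\ell$ in $L$.
\end{lemma}

\begin{proof}
{\bf Step 1.} Lift both paths from one vertex of the universal cover of $K^\circ$, and write $p_+=g\ell_+$. Choose $\ell$ reduced, within its homotopy class in $L$, so that the rank of $g$ is least.

Suppose that $g\ne1$. Lemma \ref{tree} gives a term $n$ whose hub line has $2m-10$ edges on $[\ell_+,p_+]$. By Lemma \ref{around}, at least three of them belong to $\ell$. So $\ell$ crosses an inner and an outer sector of this line at some constant height $h$. By (K1) and (K2), $\phi(h)=1$ and $h\in\Pi$, that is, $h=\theta(x)^{-1}\xi(x)$. Thus $\ell$ meets an $n$-invariant lift of the line reading $W(x)$. Therefore $n\ell_+$ is the end of another $L$-path in the same class, which contradicts Lemma \ref{tree}(c). Hence $p$ and $\ell$ are homotopic in $K^\circ$.

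Let $p$ have $d$ heavy letters. If $d=0$, then $p$ is an $L$-path, since it has no subpath $qq^{-1}$, and we are done. Assuming that $d>0$, we find a cheap replacement of $p$.

{\bf Step 2.} By Lemma \ref{return}, the path $p$ never returns through an edge of the tree by which it has entered an outer sector. So it can backtrack only by visits to single inner sectors. We replace these visits by words in the sides, with area $O(d^2)$ and without increasing the number of heavy letters. Now $p$ is reduced, and it crosses the edges of $\ell$ at heights $h_1,h_2,\dots$ relative to $\ell$.

Consider the part of $p$ within $2m$ sectors of the $j$-th crossing, and let it have $d_j$ heavy letters. We claim that $\|h_j\|\le3d_j$. This is clear if the part contains an end of $p$. Otherwise suppose that $\|h_j\|>3d_j$, and write $h_j=\xi(v)h'$, where $h'$ does not begin with a $\xi$-syllable. By (K1) we have $\|\phi(h_j)\|\le d_j$. So $\|v\|\le\|h'\|+d_j$, and therefore $\|h'\|>d_j$. Consequently, every height on this part of $p$ has a normal form that begins with $\xi(v)$ followed by a nontrivial $\theta$-syllable.

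Take an outer sector in this part, in which $\ell$ goes from $1$ to $z\in U$. Suppose that it enters by an $l$-side and leaves by an $r$-side. Then the ends of the corresponding piece of $p$ are separated from $U\times\xi(P)$ by the cut points $l(\xi(v))$ and $zr(\xi(v))$. Since the piece never has height $\xi(v)$, these points coincide, and so $z=\sigma(v^{-1})$. If both sides were of the same kind, the same argument would give $z=1$, and $\ell$ would not be reduced. Thus $\ell$ reads a full period of $W(v^{-1})^{\pm1}$. This contradicts Lemma \ref{around} and proves the claim.

{\bf Step 3.} We have $\sum\|h_j\|\le3(4m+1)d$. Slide each crossing along its sides to the corresponding $q$-edge of $\ell$. The pieces in inner sectors become loops, which we delete with total area $O(d^2)$.

Each piece in an outer sector now represents an element of $U$. Delete the closed subpaths by which it leaves $U\times\xi(P)$, and suppose that this removes $d'$ light letters in all. Replace each remaining height letter by its component in $U$. We obtain an $L$-path, and the total area is $O(|p|(d+d'))$. The new tape letters weigh at most $50md$, so the gain is at least $(\lambda-50m)d+d'$. This replacement is cheap.
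\end{proof}

\section{Subdivision of the relators}\label{gam}

\subsection{The complex $\Gamma$}

Let $N\ge1000$ be large in terms of the schemes. We build a graph of groups $\Gamma^\circ$ whose edge groups are trivial and whose vertex groups are powers of $F$.

We start with the {\em rim}. Take a vertex $o$ and, for each symbol $\mathsf s$ of arity $k$, a cycle $q_0\cdots q_N$ at $o$. Put $F^k$ at each of its other vertices, and make one more copy of $F^k$ a direct factor of the group at $o$. The generator $\mathsf s(y)$ is represented by the loop
$$y\,q_0\,y\,q_1\cdots y\,q_N\,y^{-1},$$
where $y$ is spelled coordinate by coordinate. A scheme $r(x)$, $x\in P=F^k$, then becomes a cyclic sequence of $s\ge3$ {\em steps}. Each step is a $q$-edge or a variable $x_j^{\pm1}$ in one coordinate.

For each scheme, draw an $s$-gon whose sides are its steps. Join its $i$-th corner to an interior node $z_i$ by a {\em spoke}. Join the nodes $z_i$ cyclically, and join each of them to a central node. All these $3s$ segments are called {\em bars}. Collapsing the boundary of the polygon would give a bipyramid, which is a simplicial triangulation of the sphere.

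Subdivide each bar into $N+1$ $q$-edges, put $U=P\times P$ at the new vertices and the trivial group at the nodes, and attach the resulting graph to the rim. For the $i$-th spoke, make a new copy $U_i$ of $U$ a direct factor of the group at its foot. Orient the bars, with the spokes pointing away from the rim. Given $x$, we label each bar by reading $\sigma(x)$ at its interior vertices. A spoke also reads $\sigma(x)\in U_i$ at its foot.

Each of the $2s$ regions of the polygon now has a label of the form $W(x)$. Indeed, $\sigma(x)^{-1}$ is $\sigma(x)$ with the factors of $U$ interchanged. A region along a variable step reads
$$\sigma(x)^{-1}\in U_i,\qquad x_j^{\pm1},\qquad\sigma(x)\in U_{i+1}$$
at one vertex. Their product is the image of $\sigma(x)$ under a diagonal embedding of $U$ which copies each coordinate into two or three coordinates. We take this diagonal subgroup as a tape, and add its letters to the generators with weight $3$. All other edges have weight $2$.

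Thus each region gives an embedding of a complex $L^\circ$, with $m\ge3N$, into $\Gamma^\circ$. Let $\Gamma$ be $\Gamma^\circ$ with cells for all loops $W(x)$ of all regions and for the single relators. In Section \ref{upper} the loops $W(x)$ will be filled so that (\ref{W}) holds.

\begin{lemma}\label{tape}
A taut word in a vertex group of $\Gamma^\circ$ that represents an element of a tape consists of letters of this tape. If it represents $1$, it is empty. In particular, taut paths are reduced.
\end{lemma}

\begin{proof}
Distribute the weight of each letter of the tape equally among its coordinates. Give the value $0$ to the other coordinates. Any other generator outweighs the sum of the values of its coordinates by at least $1/2$. Indeed, this sum is at most $3/2$ for a generator of weight $2$. A generator of weight $3$ shares with the tape at most one coordinate in the groups $U_i$ and at most one rim coordinate, so the sum is at most $5/2$.

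Suppose that replacing the word by a geodesic word of the tape, with $k$ letters, gains $\gamma$. Counting in each coordinate, we see that the word has at most $2\gamma$ foreign letters and at most $k+3\gamma$ letters in all. If $\gamma>0$, Lemma \ref{diag} gives a cheap replacement. Deleting a nonempty trivial word is also cheap.
\end{proof}

\subsection{The graph $Y$}

Let $Y$ be the infinite graph with a base vertex $o$, with one copy of the rim cycle for each generator $\mathsf s(y)$, and with one copy of the system of bars for each instance $r(x)$, attached along the closed path $r(x)$. The copies of the boundaries of the regions are its {\em faces}. Filling the faces and the single relators gives a complex with fundamental group $A$. Let $R$ be the kernel of $\pi_1Y\to A$.

The labels above assign a {\em position} $\pi(e)$ in the vertex group to each half-edge $e$ of $Y$. A path that arrives by $e$ and leaves by $e'$ reads the {\em syllable} $\pi(e)^{-1}\pi(e')$. At $o$, the two half-edges of $\mathsf s(y)$ have position $y$. The position of a spoke at its foot has component $\sigma(x)$ in $U_i$. So different half-edges at one vertex that lie over the same half-edge of $\Gamma^\circ$ have different positions. Reduced paths of $Y$ therefore have reduced labels, and the universal cover of $Y$ is a subtree $\Lambda_0$ of the Bass--Serre tree of $\Gamma^\circ$.

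A reduced path with five edges either passes through an interior vertex of a bar, or follows a rim cycle through a vertex other than $o$. There it reads $\sigma(x)^{\pm1}$ or $y^{\pm1}$, so its label determines it. Hence $\pi_1Y$ is the stabilizer of $\Lambda_0$, and the translates of $\Lambda_0$ form a $4$-family with $R_{\Lambda_0}=R$. The groups $R_\Lambda$ generate the kernel of $\pi_1\Gamma^\circ\to\pi_1\Gamma$.

Let $\omega$ be a cyclically reduced loop in $Y$, or a reduced loop at $o$, and let $|\omega|$ be the least weight of its label. Cutting $\omega$ at the rim vertices leaves rim edges and {\em excursions}. If $\omega$ misses the rim, it is itself an excursion. An excursion consists of whole bars of one instance and gives a closed path without backtracking in the bipyramid. So it has at least three bars.

\begin{lemma}\label{Y}
(a) Every edge and every syllable of $\omega$ has weight at most $C_0|\omega|/N$, where $C_0$ does not depend on $N$.

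(b) With area $O(|\omega|^2)$, the loop $\omega$ can be moved across faces to a word of weight $O(|\omega|)$ in the generators of $A$. If $\omega$ is trivial in $A$, its area is $O(f(O(|\omega|)))$.
\end{lemma}

\begin{proof}
Give the edges of $\mathsf s(y)$ the size $1+\|y\|$, and the edges of the bars of $r(x)$ the size $1+\|x\|$. The weight of a syllable is at most a constant times the sum of the sizes of the two adjacent edges. A bar in $\omega$ contains $N$ copies of $\sigma(x)$. If $\omega$ uses an edge of $\mathsf s(y)$, then it either traverses this whole cycle, or enters or leaves it by a spoke of an instance $r(x)$ containing $\mathsf s(y)$. In the latter case $\|y\|=O(\|x\|)$. These constants depend only on the schemes, which proves (a).

The same argument shows that the sizes of the edges of $\omega$ add up to $O(|\omega|)$. An excursion with $b$ bars of $r(x)$ can be moved across $O(b)$ faces to a path of $O(b)$ steps of $r(x)$. Now (b) follows from (\ref{W}).
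\end{proof}

\subsection{Taut paths in $\Gamma$}

Suppose that a subpath $p_1$ of a reduced path follows part of a cyclically reduced loop $\omega$ of $Y$ which is trivial in $A$. By Lemma \ref{Y}(b),
\begin{equation}\label{dehn}
\text{if the rest of $\omega$ weighs at most $0.4|\omega|$, then $p_1$ has a cheap replacement.}
\end{equation}
Indeed, replacing $p_1$ by the rest of $\omega$ gains at least $|p_1|/3$.

\begin{lemma}\label{GA}
A taut loop at $o$ that is trivial in $\pi_1\Gamma$ is empty. If a taut loop $p$ represents the image of $w\in A$, then $w$ has length $O(|p|)$ in $A$. In particular, $A$ embeds in $\pi_1\Gamma$.
\end{lemma}

\begin{proof}
Let $\ell$ be a reduced loop of $Y$ representing $w$, and write $p_+=g\ell_+$. For the first assertion take $\ell$ empty. For the second choose $\ell$ so that $g$ has least rank.

If $g\ne1$, take the term $n\in R_\Lambda$ given by Lemma \ref{tree}(a). In the second case $\Lambda\ne\Lambda_0$ by Lemma \ref{tree}(c). So in both cases at most four edges of the common segment belong to $\ell$. Thus $p$ follows all but $24$ edges of a loop $\omega$ that is trivial in $A$. For large $N$, this contradicts Lemma \ref{Y}(a) and (\ref{dehn}).

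Hence $p$ and $\ell$ are homotopic in $\Gamma^\circ$. It remains to apply Lemma \ref{tape} in the first case and Lemma \ref{Y}(b) in the second.
\end{proof}

\begin{lemma}\label{GL}
Let $L$ correspond to one of the regions. If a taut path $p$ is homotopic in $\Gamma$ to an $L$-path $\ell$, then $p$ is an $L$-path homotopic to $\ell$ in $L$.
\end{lemma}

\begin{proof}
Write $p_+=g\ell_+$. Choose $\ell$ reduced, within its class in $L$, so as to minimize first the rank of $g$ and then the length of the segment $I=[\ell_+,p_+]$ of the tree. If $g=1$, then $p$ and $\ell$ have the same $q$-edges and equal syllables, and Lemma \ref{tape} applies.

Suppose that $g\ne1$, and take the subtree $\Lambda$ of the term given by Lemma \ref{tree}(a). Among the nontrivial $n\in R_\Lambda$ whose axes share $\tau(n)-20$ edges with $I$, choose one with $\tau(n)$ least. It gives a cyclically reduced loop $\omega$ of $Y$ which is trivial in $A$. This loop consists of a part $\ell_1$ read along $\ell$, a part $p_1$ read along $p$, and a {\em gap} of $20$ edges. Call the faces lying over our region {\em $L$-faces}.

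\smallskip
$(*)$ {\em If a segment of $I\cap\Lambda$ runs along an $L$-face and contains an edge of $\ell$, then it has at most half as many edges as the face.}
\smallskip

Indeed, the lift of that face shares an edge with $\ell$. So the corresponding translation in $R_\Lambda$ takes $\ell_+$ to the end of an $L$-path in the same class. If the segment were longer, this translation or its inverse would shorten $I$. By Lemma \ref{tree}(c) it would not increase the rank.

Inside an excursion, $\ell_1$ runs along the $L$-face of that instance. By $(*)$ it contains no whole excursion. It also has no two consecutive rim edges, because a tape contains no nontrivial element of the rim factors. Hence $\ell_1$ has at most one rim edge and meets at most two excursions. If it meets one excursion in two pieces, these lie on the two spokes of the $L$-face and are joined along that face. So in every case $\ell_1$ has at most $(3N+4)/2$ edges in any excursion.

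We claim that if an excursion has only three bars, then $\ell_1$ has edges in at most one of them. Otherwise these are the three bars of an $L$-face, since two sides determine a triangle in the bipyramid. By $(*)$, the gap must lie inside this excursion. The rest of $\omega$ is then covered by $I$. Closing it up by the step of the face, if there is one, gives a shorter loop which is trivial in $A$. After cyclic reduction this loop is covered by $I$ except for at most one edge. By the choice of $n$, it is trivial in $\pi_1Y$. Thus $\omega$ is the face itself, which contradicts $(*)$.

Therefore $\ell_1$ contains at most $3/8$ of the edges of each excursion, up to an error of one edge. The syllables at the interior vertices of the bars of one excursion all have the same weight. By Lemma \ref{Y}(a), the part of $\omega$ complementary to $p_1$ weighs at most $(3/8+C_1/N)|\omega|$, with $C_1$ independent of $N$. For large $N$ this contradicts (\ref{dehn}).
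\end{proof}

\section{The upper bound}\label{upper}

\begin{proof}[Proof of Proposition \ref{emb}]
For each region, take the complex $K$ constructed from its complex $L$. Join $K$ to $\Gamma^\circ$ by the cylinder over the $1$-skeleton of $L$, giving the transverse edges weight $1$. The resulting finite complex depends only on the symbols and schemes. Attach the single relators to it, and let $H(A)$ be the fundamental group at $o$.

The estimate (\ref{W}) holds at both ends of each cylinder. So adding the cells of $\Gamma$ and of the complexes $L$ does not change the group. Lemmas \ref{K} and \ref{GL}, with $p$ empty, show that $\pi_1L$ embeds in $\pi_1K$ and in $\pi_1\Gamma$. Hence $H(A)$ is the amalgam of $\pi_1\Gamma$ with the groups $\pi_1K$ over the groups $\pi_1L$. It contains $A$ by Lemma \ref{GA}.

Suppose that a taut loop at $o$ represents an element of $\pi_1\Gamma$ and crosses a cylinder. By the normal form theorem, it crosses some cylinder, follows a path $p$ in $\Gamma$ or $K$ which is homotopic there to an $L$-path, and crosses back. By Lemma \ref{K} or \ref{GL}, $p$ is an $L$-path. Pushing it across the cylinder is then a cheap replacement. So such a taut loop lies in $\Gamma$.

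Every loop can be made taut by cheap replacements. Lemma \ref{GA} now shows that the inclusion of $A$ is bi-Lipschitz, which proves (a). It also shows that a null-homotopic loop of weight $n$ is reduced to the empty loop. If the gains are $\gamma_i$, then $\sum\gamma_i=n$, and by (\ref{cheap}) the area is at most
$$C\sum\bigl(n\gamma_i+f(C\gamma_i)\bigr)\le C\bigl(n^2+f(Cn)\bigr).$$
This proves (b).

For (c), add $c_1,\dots,c_k$ to the single relators, obtaining a group $\overline A$. The groups $\pi_1L$ embed in $H(\overline A)$. So the kernel of $H(A)\to H(\overline A)$ acts on the tree of the amalgam with trivial edge stabilizers. It is therefore the free product of a free group and of vertex stabilizers, one from each orbit. We may take one of them to be its intersection with $\pi_1\Gamma$, which contains $w$. Each conjugate of $c_i$ fixes a vertex. Applying the retractions onto these free factors, we get (c) with $\pi_1\Gamma$-conjugates in place of $A$-conjugates.

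It remains to treat an element $w\in A$, possibly trivial, which is a product of $\pi_1\Gamma$-conjugates of the $c_i$. Lift $w$ and the $c_i$ to $\pi_1Y$. In $\pi_1\Gamma^\circ$, the lift of $w$ is a product of conjugates of the lifts of the $c_i$ and of elements of $R$. This is a factorization for the $4$-family that belongs to $\overline A$. Make it irreducible, recording which $c_i$ are multiplied into each term.

The stabilizer of $\Lambda_0$ is $\pi_1Y$. So at every stage, each term is conjugate to an element of $\pi_1Y$ whose image in $A$ is a product of conjugates of the recorded $c_i$. The deleted terms give classes with product $1$. By Lemma \ref{tree}(b), at most one term survives, and it is the lift of $w$.
\end{proof}

\noindent{\bf End of proofs of Theorems \ref{th1} and \ref{th2}.}
Let $A$ be the group of Section \ref{mach}, and put $H=H(A)$. By Proposition \ref{emb} and Lemma \ref{Aup}, the group $H$ is finitely presented, $G$ is undistorted in it, and $\delta_H\preceq\overline{T^2}$.

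The group $H$ is obtained from $H(A')$ by imposing $\rho$. Suppose that a word in the generators of $A'$ has area $k$ in $H$. By Proposition \ref{emb}(c), it is a product of at most $k$ conjugates of $\rho^{\pm1}$ in $A'$. Lemma \ref{Alow} thus gives $\delta_H(Cn)\ge n^2$. It also gives $\delta_H(Cn)\ge\sum\tm(u_i)^2$ for accepted words with $\sum(1+\|u_i\|)\le2n$. In a partition of $n$, the parts with $T(n_i)=n_i$ contribute at most $n^2$ to $\sum T(n_i)^2$. Hence $\overline{T^2}(n)\le2\delta_H(Cn)$.

The language of $M$ computes $T$, hence a bound for $\delta_H$, and hence the word problem of $H$. Conversely, the word problem computes $\delta_H$, hence a bound for $T$, and hence the language. This proves Theorem \ref{th2}.

For Theorem \ref{th1}, take the machine of Lemma \ref{sparse}. Its time function is at least $n$, so Theorem \ref{th2} applies to $G$. Let $\delta_H(n)\le c\,\overline{T^2}(cn)+cn$. For each of the infinitely many $t\ge c$ given by that lemma, we get a uniform quadratic bound on $[b_t,\Phi(b_t)]$. \qed

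\begin{proof}[Proof of Corollary \ref{spec}]
If $\delta\sim n^\alpha$, take $S=\{(n,j):\delta(n)\ge2^j\}$. Membership means that $2^j\le Cn^{\lceil\alpha\rceil}$ and that some word of length at most $n$ has a diagram with at most $Cn^{\lceil\alpha\rceil}$ cells but none with fewer than $2^j$ cells. This is a $\Sigma_2^p$ condition.

Conversely, let $S$ be given. Discarding small $n$, we may assume that $j\le n$ on $S$. Write membership in $S$ as $\exists x\,\forall y\,\Psi(n,j,x,y)$, where the words $x,y$ are shorter than $n^{c-1}$ and $\Psi$ is decidable in time $n^c$. Our machine takes inputs of length $n^c$ that encode $n$, $j\le n$ and $x$, with padding. It either waits $2^{\lceil cj/2\rceil}$ steps and accepts, or guesses $y$ and accepts if $\Psi$ fails.

If $x$ is not a witness, the input is accepted in linear time. If it is a witness, the time is of order $n^c+2^{cj/2}$. So the time function is equivalent to $n^{\alpha/2}$, and Theorem \ref{th2} applies.
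\end{proof}

\section{A Dehn function which is not superadditive}

To prove Theorem \ref{th3}, we arrange that all expensive relations come from a sparse sequence of central involutions. Many copies of such a relation then cost little more than one copy. The starting group is of the type introduced by P.~Hall \cite{H}. Higman embeddings preserving the center were obtained by Ould Houcine \cite{OH}; here we also need to control the areas in the quotient.

{\bf Step 1.} Consider the group generated by $y$ and $t$ in which $y^2=1$ and the elements $z_j=[y,t^{-j}yt^j]$, $j\ge1$, are central. It is a central extension of $Q=\Z/2\wr\Z$, and the $z_j$ are independent involutions. To see this, use the shift-invariant bilinear cocycle on the base of $Q$ whose value on the $i$-th and $j$-th basis vectors is $z_{i-j}$ for $i>j$ and trivial otherwise.

Put $n_1=2$ and $n_{i+1}=2^{n_i^3}$. Let $E$ be a recursively enumerable, nonrecursive set. Kill all $z_j$ except the elements $z_{n_i}$ with $i\notin E$. We get a recursively presented group $D$ with undecidable word problem. Let $Z$ be the central subgroup generated by the $z_j$, and let $\circ$ denote central products over $Z$.

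Apply the construction of Section \ref{mach} to $G=D\circ D$, with any machine $M_1$ accepting its word problem. Omit $M_2$ and the rule (R4). Put $B=H(A)$.

Let $\overline A$ be obtained by adding the words $z_j$ from both copies of $D$ as single relators of cost $j$. A trivial word of length $n$ in $Q^2=G/Z$ now costs $O(n^3)$. The time of $M_1$ entered the proof of Lemma \ref{Aup} only through the cost of trivial words of $G$. So that proof applies with $Q^2$ in place of $G$. By Proposition \ref{emb}, the group $\overline B=B/\langle\!\langle Z\rangle\!\rangle=H(\overline A)$ has polynomial Dehn function with these costs, and it contains $Q^2$ without distortion.

{\bf Step 2.} We show that $G$ embeds in $\widehat B=B/[B,Z]$. In the notation of Lemma \ref{Aup}, make $Z$ central in $V*F(\mathsf t)$. The resulting group retracts onto $G$. It acts on the tree used for $\overline A$, with $Z$ acting trivially. The stabilizer of the axis of a relator $r$ is $Z\times\langle r\rangle$, so the relators again define a $2$-family. By Lemma \ref{tree}(a), $G$ embeds in $A/[A,Z]$.

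An element $z\in Z\cap[B,Z]$ is a product of $B$-conjugates of elements $c_i\in Z$ with $\prod c_i=1$. Apply Proposition \ref{emb}(c), and multiply the resulting equalities in $A/[A,Z]$. This gives $z=\prod c_i=1$. So $Z$ embeds in $\widehat B$. Since $G/Z$ embeds in $\overline B$, the group $G$ embeds in $\widehat B$.

{\bf Step 3.} Take two copies $B\supseteq D_1\circ D_2$ and $B'\supseteq D_2\circ D_3$. In $B*B'$, identify the generators of the two copies of $D_2$. Make the generators of $D_3$ commute with those of $B$, and the generators of $D_1$ with those of $B'$. The resulting group $H$ is finitely presented.

The subgroup $Z$ lies in both $D_1$ and $D_3$, so it is central in $H$. Therefore
$$H=(\widehat B\circ D_3)*_{D_1\circ D_2\circ D_3}(D_1\circ\widehat B'),\qquad
H/Z=(\overline B\times Q)*_{Q^3}(Q\times\overline B').$$
In particular, $H$ contains $D$ and has undecidable word problem.

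Present $H/Z$ by the relators of $H$ and the three copies of each $z_j$, at cost $j$. Both factors of this amalgam have polynomial Dehn function and contain $Q^3$ without distortion. A trivial word of length $n$ is brought into one factor by at most $n$ rewritings of a syllable, each of which multiplies the length by at most a constant. So it costs at most $2^{Cn}$ and involves only the $z_j$ with $j\le2^{Cn}$. In particular, $H/Z$ has decidable word problem.

The following relations hold in $H$: the three copies of $z_j$ are equal, they are central, $z_j^2=1$, and $z_j=1$ if $j$ is not one of the $n_i$. They form a recursive list, so their areas are computable. Hence there is a recursive function $\Omega$ with this property: every trivial word of $H$ of length at most $n$ can be transformed, with area at most $\Omega(n)$, into a product of distinct elements $z_{n_i}$ with $n_i\le2^{Cn}$. This product is again trivial in $H$. For large $i$ we have $2^{Cn_i^2}<n_{i+1}$, and so
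$$\delta_H(n_i^2)\le\Omega(n_i^2)+\delta_H(C'n_i).$$

The function $\delta_H$ has no recursive upper bound. Thus $\delta_H(C'n_i)\ge\Omega(n_i^2)+n_i^2$ for infinitely many $i$. For these $i$ we have $\delta_H(n_i^2)\le2\delta_H(C'n_i)$.

Suppose that $\delta_H$ were equivalent to a superadditive function. Then, for some $c>0$ and all large $i$, we would have $n_i\,\delta_H(C'n_i)\le c\,\delta_H(n_i^2)+cn_i^2$. For the above values of $i$ this gives $n_i\le3c$, which is absurd. Theorem \ref{th3} is proved. \qed

\section{Appendix: A sparse language in every degree}

\begin{lemma}\label{sparse}
Let $\mathbf d$ be a recursively enumerable degree and $\Phi$ a recursive function. There are a machine whose language has degree $\mathbf d$, numbers $b_t\ge t$ and a constant $C$ such that, for infinitely many $t$, its time function satisfies
$$\overline{T^2}(n)\le Cn^2\qquad\text{for }b_t\le n\le t\,\Phi(b_t).$$
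\end{lemma}

\begin{proof}
Let $k_1,k_2,\dots$ be a recursive enumeration, without repetitions, of an infinite set $E$ of degree $\mathbf d$. Put $n_0=0$, and consider the following process. At stage $t$ it computes $k_t$ and prints, in unary, each $n_s$ with $s<t$ and $k_t<k_s$. Let $c_t$ be the number of steps made so far. The process then computes
$$b_t=c_t^2,\qquad n_t=n_{t-1}+t\,\Phi(b_t)+1.$$
Our machine runs this process and accepts a unary input as soon as it is printed. An input printed by stage $t$ is accepted in time $O(c_t)$.

Call $t$ {\em final} if $k_{t'}>k_t$ for all $t'>t$. There are infinitely many final stages, and the accepted numbers are the $n_s$ with $s$ not final. The set $E$ decides whether a stage is final. Conversely, if $t$ is final and $k<k_t$, then $k\in E$ exactly when $k$ is among $k_1,\dots,k_t$. So the language has degree $\mathbf d$.

Let $t$ be final. Every accepted $n_s$ with $s<t$ is printed by stage $t$, since $k_{t'}<k_s$ with $t'>t$ implies $k_t<k_s$. Hence $T(n)\le\max(n,O(c_t))$ for $n<n_t$. For these $n$ we get $\overline{T^2}(n)\le n^2+O(nb_t)$, as required.
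\end{proof}

\end{document}
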